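\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}\newcommand{\E}{\mathbb E}
\newcommand{\QQ}{\mathbf Q}\newcommand{\EQ}{\mathbf E}
\newcommand{\U}{\mathcal U}\newcommand{\F}{\mathcal F}\newcommand{\Sk}{\mathcal S}
\newcommand{\G}{\mathcal G}\newcommand{\D}{\mathcal D}\newcommand{\M}{\mathcal M}
\newcommand{\Hh}{\mathcal H}\newcommand{\nn}{\mathfrak n}
\newcommand{\eps}{\varepsilon}\newcommand{\vt}{\vartheta}\newcommand{\one}{\mathbf 1}

\title{How long does the infinite snake need to cover\\ the four-dimensional torus?}
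\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The infinite snake is the simple random walk indexed by a critical Galton--Watson tree conditioned to survive. Its critical dimension is four. We determine the limit law of the number $\mathcal C_N$ of vertices it needs to cover $(\Z/N\Z)^4$. If the offspring law has variance $\sigma^2>0$ and an exponential moment, then
\[
\frac{\pi^2\,\mathcal C_N}{4\sigma^2N^4\log N}-4\log N+5\log\log N
\]
converges in distribution to a Gumbel variable, shifted by the logarithm of the mass of a critical Gaussian multiplicative chaos. The same chaos governs the location of the last uncovered points. The coefficient $5$ differs from the coefficient $1$ known for the planar random walk. The proof rests on an analysis of branching random walks conditioned to avoid a point.
\end{abstract}

\section{Introduction}
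Two well-studied objects express the fact that the planar simple random walk (SRW) is only just recurrent. One is the walk conditioned to avoid the origin. The other is the cover time of the torus, whose fluctuations are those of the maximum of a logarithmically correlated field. They are linked: the conditioned walk describes what is seen from a point that is covered late \cite{CPV}.

For the infinite snake the critical dimension is four \cite{BC}, and Rey and Teixeira \cite{RT} constructed the counterpart of the first object, the snake in $\Z^4$ conditioned to avoid the origin. This paper treats the counterpart of the second.

Throughout, $\mu$ is a law on $\{0,1,\dots\}$ with mean $1$, variance $\sigma^2>0$ and some finite exponential moment.

\begin{Def}
The Kesten tree has an infinite spine $u_0,u_1,\dots$. Besides $u_{k+1}$, the vertex $u_k$ has $i$ children with probability $(i+1)\mu(i+1)$, and each of them is the root of a $\mu$-Galton--Watson tree, all choices being independent. The \emph{infinite snake} on $\T_N=(\Z/N\Z)^4$ is the SRW indexed by this tree, started at a uniform point. We list $u_0$, then the trees attached to $u_0$ in depth-first order, then $u_1$, and so on; this refines the partial order of \cite{RT}. Let $\U_N(t)$ be the set of sites not visited by the first $\lfloor t\rfloor$ vertices. The \emph{cover time} is $\mathcal C_N=\min\{t:\U_N(t)=\emptyset\}$.
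\end{Def}

To describe the limit, let $\T=(\R/\Z)^4$, let $\mathsf G$ be the mean-zero Green function of $-\Delta$ on $\T$, and let $\mathcal W$ be a white noise. The \emph{membrane field} $\Psi=-\sqrt8\,\pi\,\mathsf G*\mathcal W$ has covariance $-\log|x-y|$ plus a smooth function near the diagonal. Fix a smooth radial probability density $\theta$ supported in the unit ball, with $\theta(0)>0$, and put
\[
\theta_r=r^{-4}\theta(\cdot/r),\qquad \Psi_\eps=\theta_\eps*\Psi,\qquad \M_\eps(dx)=\exp\big(\sqrt8\,\Psi_\eps(x)-4\E[\Psi_\eps^2]\big)dx .
\]
We use the following known result, which holds for every field with such a covariance and is applied in charts; see \cite{DRSV,Pow1}, \cite[Section 5]{JSW}, \cite[Section 2.5]{Pow2} and \cite{Lac}.

\begin{Thm}[Critical chaos]\label{gmc}
As $\eps\to0$, the variables $\sqrt{\log(1/\eps)}\,\M_\eps(\T)$ are tight, and the measures $(\sqrt8\,\E[\Psi_\eps^2]-\Psi_\eps)\M_\eps$ converge weakly in probability to a finite positive measure $\D$ with full support.
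\end{Thm}

For $z\in\R$ set
\[
t_N(z)=\frac{4\sigma^2}{\pi^2}N^4\log N\,\big(4\log N-5\log\log N+z\big).
\]

\begin{Thm}\label{main}
There is a constant $c_\mu\in(0,\infty)$ such that, for every $z\in\R$ and every finite union of boxes $O\subset\T$,
\[
\lim_{N\to\infty}\PP\big[\U_N(t_N(z))\cap NO=\emptyset\big]=\E\big[\exp\big(-c_\mu e^{-z}\D(O)\big)\big].
\]
In particular, with $\mathfrak G$ a standard Gumbel variable independent of $\D$,
\[
\frac{\pi^2\,\mathcal C_N}{4\sigma^2N^4\log N}-4\log N+5\log\log N\ \Longrightarrow\ \mathfrak G+\log\big(c_\mu\D(\T)\big).
\]
\end{Thm}

\begin{Rem}
The planar cover time is $\frac2\pi N^2\log N\,(2\log N-(1+o(1))\log\log N)$ \cite{BK,Abe}. In our coefficient $5=1+4$, the $1$ comes from a ballot estimate, as in the plane. The $4$ has no planar analogue. It appears because a branching random walk from $y$ hits the origin with probability $\big(2\sigma^2|y|^2(\log|y|-\log\log|y|+O(1))\big)^{-1}$.
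\end{Rem}

\paragraph{Open questions.} We do not compute $c_\mu$, and we do not know the weakest moment assumption on $\mu$. We expect the same limit for the tree conditioned to have $\lfloor t_N(z)\rfloor$ vertices, but do not prove it. It would also be interesting to show that the picture around a late point is a Poisson soup of the conditioned snakes of \cite{RT}.

\paragraph{Previous works.} In two dimensions the leading order of the cover time was found in \cite{DPRZ}, the second order in \cite{BK,Abe}, and tightness (on the sphere) in \cite{BRZ}. Limit laws appeared in 2026, in the preprints \cite{LS} for wired domains, \cite{DRZ} for Brownian motion on the torus and \cite{Zhou} for the discrete torus. For tree-indexed walks in dimension $d\ge5$, Zhu \cite{Zhu2} found the leading order of the covering threshold, and Schapira \cite{Sch} proved Gumbel fluctuations for branching interlacements. We know of no published result on covering in dimension four. In that dimension the range and the hitting probabilities were studied in \cite{LGL,Zhu1}.

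Two sources are closest to our methods. Berestycki, Hutchcroft and Jego \cite{BHJ} studied thick points of four-dimensional branching Brownian motion. The analysis of pioneers through a radial differential equation comes from their work, which also contains the continuum version of the expansion in Proposition \ref{hit}. The modified second moment method of Section \ref{local} is that of Bramson, Ding and Zeitouni \cite{BDZ}, used for cover times in \cite{DRZ}.

\paragraph{Proof ideas.} The planar proofs use isomorphism theorems or excursion counts, and we have neither. We separate the top $(\log\log N)^{30}$ logarithmic scales from the others. On the top scales we couple the whole occupation field with $\Psi$, so that their contribution is given by Theorem \ref{gmc}. On the other scales we condition the snake to avoid a point. The normalized number of particles entering concentric balls is then almost a martingale, and ballot estimates become gambler's ruin estimates. The constant in the local estimate exists because the probability of being the first point of a cluster of uncovered points is monotone in the number of particles. To join the two regimes we condition on a sparse random skeleton of the tree, which leaves a system with finite range of dependence.

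\paragraph{Organization of the paper.} Section \ref{prelim} contains estimates for one branching random walk. Section \ref{local} computes the probability that a cube is not covered. Section \ref{gauss} proves the Gaussian approximation, and Section \ref{torus} proves Theorem \ref{main}.

\section{Preliminaries}\label{prelim}
\paragraph{Notation.} Constants $c,C$ depend on $\mu,\theta,z,O$ and may change from line to line. We write $\nn(j)$ for a deterministic positive quantity that is $O(j^{-A})$ for every $A$, and $\pm\nn(j)$ for a term bounded by such a quantity. For $x\in\R^4$, $B(x,r)$ is the set of lattice points within distance $r$ of $x$. Its boundary consists of its points that have a neighbour outside. The SRW has transition operator $P$ and Green function $G(y)=\frac2{\pi^2}|y|^{-2}+O(|y|^{-4})$; see \cite{LL} for this and other standard random walk estimates. We set $\kappa=1/(2\sigma^2)$ and let $f$ be the generating function of $\mu$.

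A \emph{branching random walk} (BRW) is a SRW on $\Z^4$ indexed by a $\mu$-Galton--Watson tree, with law $\PP_y$ when started at $y$. The \emph{pioneers} of a set $B$ are the vertices located in $B$ with no strict ancestor in $B$. \emph{Pruning at $B$} means deleting their strict descendants. Given the pruned process, the subtrees of the pioneers are independent BRWs.

For $V:\Z^4\to[0,\infty]$ with finite support, let $\ell(V)$ be the sum of $V$ over the positions of all vertices, and $u_V(y)=1-\E_y[e^{-\ell(V)}]$. Then
\begin{equation}\label{uV}
1-u_V=e^{-V}f(1-Pu_V).
\end{equation}
Where $V=0$ this reads
\begin{equation}\label{eq}
u=\Gamma(Pu),\qquad \Gamma(v)=1-f(1-v)=v-\tfrac{\sigma^2}2v^2+O(v^3).
\end{equation}
On $[0,1]$ the function $\Gamma$ is increasing and $1$-Lipschitz, and $\Gamma(v)\le v-cv^2$.

\paragraph{The radial equation.} If $v(y)=\kappa|y|^{-2}g(\log|y|)$, with $g$ and its first four derivatives bounded, Taylor's formula gives
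\begin{equation}\label{taylor}
\Gamma(Pv)-v=\tfrac\kappa8|y|^{-4}(g''-2g'-2g^2)+O(|y|^{-6}).
\end{equation}
The equation $g''=2g'+2g^2$ has eigenvalues $0$ and $2$ at the origin. The centre manifold theorem \cite{Carr} provides a $C^6$ function $\psi$, with $\psi(0)=\psi'(0)=0$, such that all small solutions of $g'=-\psi(g)$ solve it. Substituting, $\psi(\vt)=\vt^2-\vt^3+O(\vt^4)$. For $\vt\in[0,\vt_0]$, with $\vt_0$ small, let $g_\vt$ be the solution of $g'=-\psi(g)$ on $[-1,\infty)$ with $g_\vt(0)=\vt$. Put $\Theta(\vt)=g_\vt(1)=\vt-\vt^2+O(\vt^3)$. The small positive solutions are translates of each other. Since $(1/g)'=1-g+O(g^2)$, each satisfies
\begin{equation}\label{gasym}
1/g(t)=t-\log t+\text{constant}+o(1),\qquad t\to\infty.
\end{equation}

\begin{Lem}\label{apriori}
A BRW reaches distance $r$ from its starting point with probability at most $Cr^{-2}$. For $r$ large and $|y|\ge2r$, it hits $B(0,r)$ from $y$ with probability at most $C|y|^{-2}/\log(|y|/r)$.
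\end{Lem}
\begin{proof}
Consider $\bar u(y)=A((r-y_1)_++\sqrt A)^{-2}$ on $\{y_1<r\}$, with $r$ an integer, and $\bar u(y)=A|y|^{-2}/\log(|y|/r)$ on $\{|y|>2r\}$. Both satisfy $|P\bar u-\bar u|\le C\bar u^2/A$, hence $\Gamma(P\bar u)\le\bar u$ if $A$ is large. By induction on the number of generations, the first bounds the probability of hitting $\{y_1\ge r\}$, which proves the first claim. By that claim the second function bounds the probability of hitting $B(0,r)$ on the boundary of $B(0,2r)$, and the same induction applies.
\end{proof}

\begin{Lem}\label{compare}
Let $j$ be large, $\vt\in[0,\vt_0]$ and $e^{-j}\le\delta\le1$. Let $u$, with values in $[0,1]$, solve \eqref{eq} outside $B=B(x,e^j)$ and vanish at infinity. If $u=\kappa e^{-2j}(\vt+O(\delta))$ on the boundary of $B$, then outside $B$
\[
u(y)=\kappa|y-x|^{-2}\big(g_\vt(\log|y-x|-j)+O(\delta)\big).
\]
\end{Lem}
\begin{proof}
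Let $v$ be the main term. By \eqref{taylor}, $|u-v|\le P|u-v|+C|y-x|^{-6}$ outside $B$, while $|u-v|\le C\delta e^{-2j}$ on the boundary. The SRW from $y$ hits $B$ with probability at most $Ce^{2j}|y-x|^{-2}$, and $\sum_{y'\notin B}G(y-y')|y'-x|^{-6}\le Ce^{-2j}|y-x|^{-2}$. Optional stopping concludes.
\end{proof}

The next lemma says that a BRW forgets the direction from which it came.

\begin{Lem}\label{forget}
Let $r$ be large and let $\mathcal L_y$ be the law under $\PP_y$ of the occupation measure restricted to $B(0,r)$. For $2r\le|y|\le|y'|\le2|y|$, in total variation norm,
\[
\|\mathcal L_y-\mathcal L_{y'}\|\le C|y|^{-2}\Big(\sqrt{r/|y|}+\frac{|y'|-|y|}{|y|}\Big).
\]
\end{Lem}
\begin{proof}
Finite signed measures on $\mathbb N^{B(0,r)}$ form a commutative Banach algebra under convolution. Put $v(y)=1-\mathcal L_y$, where $1$ is the unit mass at the zero configuration. Outside the ball, $(I-P)v=-\Upsilon(Pv)$ with $\Upsilon(a)=f(1-a)-1+a$. If $1-a$ and $1-a'$ are probability measures, then $\|1-f'(1-a)\|\le\sigma^2\|a\|$, and so
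\begin{equation}\label{lip}
\|\Upsilon(a)-\Upsilon(a')\|\le\sigma^2\max(\|a\|,\|a'\|)\,\|a-a'\|.
\end{equation}
Fix a small $\eta>0$. By Lemma \ref{apriori} there is $r_1=C(\eta)r$ with $\|v(y)\|\le\eta|y|^{-2}$ for $|y|\ge r_1/4$, and the claim holds for $|y|\le2r_1$. For $|y|\ge r_1/3$ we have $\|(I-P)v\|\le C|y|^{-4}$. The usual difference estimate, applied to linear functionals of $v$, then gives $\|\nabla v(y)\|\le C|y|^{-3}$ there. Extend lattice functions to $\R^4$ by rounding. By the gradient bound it suffices to show that the bounded function
\[
\omega(t)=t^2\sup_{|y|=|y'|=t}\|v(y)-v(y')\|,\qquad t\ge2r_1,
\]
is at most $C\sqrt{r_1/t}$.

Let $\chi$ be a smooth cutoff at scale $r_1$, equal to $0$ on $B(0,r_1/2)$ and to $1$ outside $B(0,r_1)$. Then $S=(I-P)(\chi v)$ vanishes on $B(0,r_1/3)$ and $\|S(x)\|\le C|x|^{-4}$. From $\chi v=G*S$ we get, for $|y|\ge2r_1$,
\[
v(y)=\frac2{\pi^2}\int|y-x|^{-2}S(x)\,dx+O(|y|^{-5/2}).
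\]
Let $|y|=|y'|=t$. On the sphere $|x|=t'$, the kernel $|y-x|^{-2}-|y'-x|^{-2}$ has mean zero, and its absolute value has mean at most $Ct^{-2}\min(t/t',t'/t)$. So only the oscillation of $S$ on this sphere matters. By \eqref{lip} it is at most $C\eta\,t'^{-4}(\omega(t')+1/t')$ when $t'\ge2r_1$. Hence
\[
\omega(t)\le C\sqrt{r_1/t}+C\eta\int_{2r_1}^\infty\min(t/t',t'/t)\,\omega(t')\frac{dt'}{t'},
\]
with $C$ independent of $\eta$. The integral operator maps $1$ to at most $2$ and $t^{-1/2}$ to at most $3t^{-1/2}$. For $\eta$ small, iterating the inequality finishes the proof.
\end{proof}

\begin{Prop}\label{hit}
Let $V=v\one_{\{0\}}$ with $v\in(0,\infty]$. There is a positive solution $g^v$ of $g'=-\psi(g)$ such that $u_V(y)=\kappa|y|^{-2}\big(g^v(\log|y|)+O_v(|y|^{-1/3})\big)$ as $|y|\to\infty$.
\end{Prop}
\begin{proof}
By Lemma \ref{forget}, $u_V=\kappa e^{-2j}(\vt_j+O(e^{-j/2}))$ on the boundary of $B(0,e^j)$, for some numbers $\vt_j$. The probability of hitting the origin is of order $|y|^{-2}/\log|y|$ \cite{Zhu1}, and $u_V$ lies between this probability and $1-e^{-v}$ times it. Thus $\vt_j\asymp1/j$. Lemma \ref{compare} gives $\vt_{j+1}=\Theta(\vt_j)+O(e^{-j/2})$. Writing $\vt_j=g_{\vt_0}(j+c_j)$, we find $c_{j+1}-c_j=O(j^2e^{-j/2})$. So $c_j$ converges at this rate, and Lemma \ref{compare} handles the intermediate radii.
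\end{proof}

From now on $g=g^\infty$, and $c_0$ is its constant in \eqref{gasym}. We also need weak and smooth killing.

\begin{Lem}\label{smooth}
Let $V=\vt\frac{\pi^2\kappa}2\theta_\rho(\cdot-x)$, with $0\le\vt\le1$ and $\rho$ large. Then $u_V(y)\le C\vt(\rho+|y-x|)^{-2}$. There is a continuous function $b(r)=\log r+O(1)$ such that, for $|y-x|=r\rho$ with $r\ge1$,
\[
u_V(y)=\kappa|y-x|^{-2}\Big(\vt-b(r)\vt^2+O\big((\vt^3+\rho^{-1/2})\log^2(2r)\big)\Big).
\]
\end{Lem}
\begin{proof}
By \eqref{uV}, $(I-P)u_V\le V$, so $u_V\le G*V$, which is the first claim. Consequently
\[
u_V=G*\big[V(1+O(\rho^{-2}))-\tfrac{\sigma^2}2(Pu_V)^2(1+O(\rho^{-2}))\big].
\]
Let $\phi=|\cdot|^{-2}*\theta$, which equals $|\cdot|^{-2}$ outside the unit ball. Inserting the first claim in this identity shows that $u_V$ differs from $\kappa\vt\rho^{-2}\phi((y-x)/\rho)$ by at most $C(\vt^2\log(2+r)+\rho^{-1/2})(\rho+|y-x|)^{-2}$, for all $r\ge0$. Inserting this in turn gives the expansion, with $b(|y|)=\frac{|y|^2}{2\pi^2}(|\cdot|^{-2}*\phi^2)(y)$.
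\end{proof}

\section{Branching random walks conditioned to avoid a point}\label{local}
\subsection{Notation and statement}
Put $\gamma_j=(\log j)^2$ and $\beta_j=(\log j)^3$. All levels $j$ are integers larger than a suitable constant. A \emph{level-$j$ cube} is a dyadic cube of $\Z^4$ whose side is the largest power of $2$ not exceeding $e^{j-\gamma_j}$. Let $B_j(x)$ be the ball of radius $e^j$ around the centre of the level-$j$ cube containing $x$. Both the cubes and the balls are nested. Define
\[
Z_j(x)=\kappa e^{-2j}\,\#\{\text{pioneers of }B_j(x)\},\qquad T_j=g(j)Z_j,\qquad W_j=\psi(g(j))Z_j-4 .
\]
By \eqref{gasym},
\begin{equation}\label{TW}
T_j=(4+W_j)(j+O(\log j)).
\end{equation}
In this section we fix a level-$J$ cube $Q$ and start finitely many independent BRWs from arbitrary points of the boundary of its ball $B_J$. Thus $T_J$ and $W_J$ are deterministic. We write $\U$ for the set of unvisited sites, assume
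\[
-\beta_J/J\le W_J\le2J^{-0.45},\qquad\text{and put}\quad w=|W_J|+\beta_J/J .
\]

\begin{Prop}\label{cube}
(a) $\PP[Q\cap\U\ne\emptyset]\le C|Q|e^{-T_J}w$.

(b) There is $c_*\in(0,\infty)$ such that $\PP[Q\cap\U\ne\emptyset]=(c_*+o(1))|Q|e^{-T_J}W_J$ as $J\to\infty$, uniformly over initial configurations with $W_J\ge\beta_J^2/J$.
\end{Prop}

\subsection{Auxiliary results}
Fix $x\in Q$, and let $\F_j$ be generated by the process pruned at $B_j(x)$. This filtration grows as $j$ decreases. The pioneers of $B_j(x)$ are at distance $e^j(1\pm\nn(j))$ from $x$, so Proposition \ref{hit} gives
\begin{equation}\label{unc}
\PP[x\in\U\mid\F_j]=\exp\big(-Z_j(g(j)\pm\nn(j))\big).
\end{equation}
This is $(1\pm\nn(j))e^{-T_j}$ when $T_j\le5j$. Let $\QQ=\PP[\,\cdot\mid x\in\U]$, with expectation $\EQ$. All estimates below are uniform in $x$.

\begin{Lem}\label{step}
On $\{|W_j|\le2j^{-0.4}\}$, for $|a|\le1/3$,
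\[
\EQ\big[e^{aj(W_{j-1}-W_j)}\mid\F_j\big]=\exp\big(4a^2(1+O(j^{-0.4}))\pm\nn(j)\big).
\]
\end{Lem}
\begin{proof}
Lemma \ref{compare}, applied to $u(y)=1-\E_y[e^{-\vt Z_{j-1}}]$, gives $\E[e^{-\vt Z_{j-1}}\mid\F_j]=\exp(-Z_j(\Theta(\vt)\pm\nn(j)))$. Put $g_-=g(j-1)$, so that $\Theta(g_-)=g(j)$ and $\Theta'(g_-)=\psi(g(j))/\psi(g_-)$. By \eqref{unc}, for $|\lambda|\le g_-/2$,
\begin{align*}
\log\EQ[e^{\lambda Z_{j-1}}\mid\F_j]&=Z_j\big(\Theta(g_-)-\Theta(g_--\lambda)\pm\nn(j)\big)\\
&=Z_j\Big(\lambda\frac{\psi(g(j))}{\psi(g_-)}+\lambda^2(1+O(1/j))\pm\nn(j)\Big).
\end{align*}
Take $\lambda=aj\psi(g_-)$. Then $Z_j\lambda^2=a^2(4+W_j)(1+O(j^{-1}\log j))$.
\end{proof}

On the same event, $j(W_{j-1}-W_j)$ therefore has uniformly exponential tails. Expanding in $a$, with $a$ a root of the error term $\nn(j)$, shows that $W_{j-1}-W_j$ has conditional mean $\pm\nn(j)$ and variance $8j^{-2}(1+O(j^{-0.4}))$. The exponential Chebyshev inequality also gives, on $\{|W_j|\le j^{-0.4}\}$,
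\begin{equation}\label{short}
\QQ\Big[\max_{j-5\gamma_j\le i\le j}|W_i-W_j|>\frac{\beta_j}{10j}\ \Big|\ \F_j\Big]\le\nn(j).
\end{equation}
Consider the barrier events
\[
A_i^\pm=A_i^\pm(x)=\{\pm\beta_j/j\le W_j\le j^{-0.4}\text{ for all }i\le j\le J\},
\]
and the measure $\nu(dy)=(16\sqrt\pi)^{-1}ye^{-y^2/16}dy$ on $(0,\infty)$, which satisfies $\int y\,\nu(dy)=1$.

\begin{Lem}\label{ballot}
There is a constant $L_0$ such that the following holds for $L_0\le i\le J$ and $A_i=A_i^\pm$.
\begin{enumerate}
\item[(i)] $\QQ[A_i]\le C\sqrt i\,w$ if $i\le J/2$. In all cases $\QQ[A_i]\le Ciw$.
\item[(ii)] $\QQ[A_{i+1},\,W_i>(W_J)_++i^{-0.45}]\le\nn(i)w$.
\item[(iii)] $\EQ[W_i;A_i]=W_J+O(\beta_J/J+i^{-0.4}w)$.
\item[(iv)] Let $\phi\in C_c^\infty(0,\infty)$ and $L\ge L_0$ be fixed. If $W_J\ge\beta_J^2/J$, then as $J\to\infty$,
\[
\EQ[\phi(\sqrt LW_L);A_L^+]=\sqrt L\,W_J\Big(\int\phi\,d\nu+O_\phi(L^{-0.4})+o(1)\Big).
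\]
\end{enumerate}
\end{Lem}
\begin{proof}
Let $\Sigma=\max_{L_0\le i\le J/2}\QQ[A_i]/\sqrt i$ (zero if there is no such $i$) and $w'=w+\Sigma$. Since $Jw\ge1$, we have $\QQ[A_i]\le2iw'$ for all $i\ge L_0$. We first prove (ii) and (iii) with $w'$ in place of $w$, with constants independent of $L_0$.

Let $i<J$ and $i'=\min(i^2,J)$. On $A_{i'}$ we have $W_{i'}\le(W_J)_++i^{-0.8}$. Lemma \ref{step}, with $a=\sqrt i/k$ at level $k$, gives $\EQ[e^{\sqrt i(W_i-W_{i'})};A_{i+1}]\le C\QQ[A_{i'}]$. Hence
\begin{equation}\label{up}
\EQ\big[1+W_i;\,A_{i+1},\,W_i>(W_J)_++i^{-0.45}\big]\le\nn(i)w',
\end{equation}
which contains (ii).

Let $\zeta$ be the largest level at which the constraint fails. Failures at the upper barrier are covered by \eqref{up}. At a failure of the lower barrier at level $k$ we have $|W_k|\le3\beta_k/k$, unless the last jump exceeds $\beta_k/k$; such jumps contribute $\nn(k)w'$ to $\EQ[|W_\zeta|;\zeta=k]$. Also $\QQ[k\le\zeta<2k]\le\sqrt{2k}\,\Sigma$ if $4k\le J$. Summing over dyadic blocks,
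\begin{equation}\label{death}
\EQ[|W_\zeta|;\zeta\ge i]\le C\beta_J/J+Ci^{-0.4}w'.
\end{equation}
The drifts contribute $\sum_{k>i}\nn(k)\QQ[A_k]\le\nn(i)w'$, so optional stopping yields (iii).

Now let $i\le J/2$ and $b_i=3\beta_i/i$. On $A_{2i}$, Lemma \ref{step} shows that
\[
M_k=1-\exp\Big(-\sqrt i\,(W_k+b_i)-\frac{2i-k}{2i}\Big),\qquad k=2i,\dots,i,
\]
stopped at $\zeta$, is a supermartingale. Its final value is at least $1-e^{-1/2}$ on $A_i$. Elsewhere it is nonnegative unless the last jump exceeds $\beta_i/i$, so its negative part has mean at most $\nn(i)$. Thus $\QQ[A_i\mid\F_{2i}]\le C\sqrt i(W_{2i}+b_i)$ on $A_{2i}$. Taking expectations and using (iii), we get $\Sigma\le Cw+CL_0^{-0.4}(w+\Sigma)$. For $L_0$ large this gives $\Sigma\le Cw$, and (i)--(iii) follow.

For (iv), extend $\phi$ to an odd function. With $\mathcal N$ standard normal, put
\[
\Phi_k(y)=\E\,\phi\big(\sqrt Ly+\sqrt{8(1-L/k)}\,\mathcal N\big).
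\]
This function is odd, its $m$-th derivative is $O_\phi(L^{m/2})$, and it is the convolution of $\Phi_{k-1}$ with a centred Gaussian law of variance $8/(k(k-1))$. A third order Taylor expansion gives, on $A_k^+$,
\[
\big|\EQ[\Phi_{k-1}(W_{k-1})\mid\F_k]-\Phi_k(W_k)\big|\le C_\phi Lk^{-2.4}.
\]
By (i) these errors add up to at most $C_\phi(L^{0.1}w+LJ^{-1.4})$. The stopped paths are controlled by \eqref{death}, because $|\Phi_k(y)|\le C_\phi\sqrt L|y|$. Finally $w\sim W_J$, and $\Phi_J(W_J)/(\sqrt LW_J)\to\E\phi'(\sqrt8\mathcal N)=\int\phi\,d\nu$.
\end{proof}

For two points we only need a crude bound. Let
\[
D_j(y)=\{y\in\U,\ 4j+\beta_j/2\le T_j(y)\le5j\}.
\]

\begin{Lem}\label{pair}
Let $x,y\in Q$ with $|x-y|\ge e^{j+\gamma_j}$, and let $E$ be determined by the process pruned at $B_j(y)$. Then $\PP[E,\,x\in\U,\,D_j(y)]\le Ce^{-4j-\beta_j/2}\,\PP[E,\,x\in\U]$.
\end{Lem}
\begin{proof}
Let $E'$ be the event that $E$ holds, the pruned process avoids $x$, and $T_j(y)$ is in the required range. By \eqref{unc} the left side is at most $Ce^{-4j-\beta_j/2}\PP[E']$. On $E'$ there are at most $Cj^2e^{2j}$ pioneers. By Lemma \ref{apriori} their subtrees all avoid $x$ with probability at least $1-Cj^2e^{-2\gamma_j}\ge1/2$. Hence $\PP[E']\le2\PP[E,x\in\U]$.
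\end{proof}

\subsection{Proof of Proposition \ref{cube}}
\emph{Step 1: the upper bound.} We claim that for $L_0\le j<J$,
\begin{equation}\label{excl}
\PP\big[\exists x\in Q\cap\U:\ A^-_{j+1}(x)\setminus A_j^-(x)\big]\le\nn(j)|Q|e^{-T_J}w.
\end{equation}
A failure of the upper barrier is handled by a union bound over $x$ and Lemma \ref{ballot}(ii). The event $E=A_{j+1}^-\cap\{W_j<-\beta_j/j\}$ depends on $x$ only through its level-$j$ cube. On $E$ we have $T_j\le4j-\beta_j/2$ by \eqref{TW}. So \eqref{unc} gives
\[
\PP[E]\le Ce^{4j-\beta_j/2}\,\PP[E,x\in\U]\le Ce^{4j-\beta_j/2}e^{-T_J}jw .
\]
There are at most $C|Q|e^{-4j+4\gamma_j}$ level-$j$ cubes in $Q$, which proves \eqref{excl}. Sum over $j$, and add $\sum_x\PP[x\in\U,A_{L_0}^-]\le C|Q|e^{-T_J}w$. This proves (a).

From now on $W_J\ge\beta_J^2/J$. We fix a large $L$, let $J\to\infty$, and write $\Pi=|Q|e^{-T_J}W_J$ and $r_L=2e^{L-\gamma_L}$. Call $x$ \emph{typical} if $A_L^+(x)$ holds and $D_j(x)$ holds for all $L-3\gamma_L\le j\le J$. By \eqref{TW} and \eqref{short},
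\begin{equation}\label{typ}
\QQ[A_L^+,\ x\text{ is not typical}]\le\nn(L)W_J .
\end{equation}

\emph{Step 2: uncovered points are typical.} We show that
\begin{equation}\label{atyp}
\PP[Q\cap\U\text{ contains a point that is not typical}]\le(CL^{-0.4}+o(1))\Pi .
\end{equation}
By \eqref{excl}, \eqref{typ} and Lemma \ref{ballot}(ii), it suffices to treat the level-$L$ cubes for which $A_L^-\setminus A_L^+$ holds and $W_L\le2L^{-0.45}$. Apply (a) at level $L$ to each of them, conditionally on $\F_L$, and use \eqref{unc}. The resulting bound is
\[
Ce^{-T_J}\sum_{x\in Q}\EQ\big[|W_L|+\beta_L/L;\,A_L^-\setminus A_L^+\big].
\]
Each expectation is at most $\EQ[W_L;A_L^-]-\EQ[W_L;A_L^+]+3\frac{\beta_L}L\QQ[A_L^-]$. Lemma \ref{ballot}(i) and (iii) now give \eqref{atyp}.

\emph{Step 3: typical points are close to each other.} Let $x,y\in Q$ with $|x-y|>r_L$. Put $i=\lfloor\log|x-y|\rfloor$, $j=\lfloor i-\gamma_i\rfloor$ and $k=\max(i+2,L)$. Then $j\ge L-3\gamma_L$ and $B_j(y)\subset B_k(x)$. By Lemma \ref{pair} with $E=A_k^+(x)$, both points are typical with probability at most $Ce^{-4j-\beta_j/2}e^{-T_J}kW_J$. For given $x$ and $i$ there are at most $Ce^{4i}$ choices of $y$. Therefore
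\begin{equation}\label{pairs}
\E\,\#\{\text{pairs of typical points at distance}>r_L\}\le\nn(L)\Pi .
\end{equation}

\emph{Step 4: the constant.} Call $x\in\U$ a \emph{leader} if it is the lexicographically smallest point of $\U\cap B(x,r_L)$. Distinct leaders are more than $r_L$ apart. The smallest point of $Q\cap\U$ is a leader unless it lies within $r_L$ of $Q^c$, and the expected number of uncovered points in that layer is $o(\Pi)$. By \eqref{typ}--\eqref{pairs} and the Bonferroni inequalities,
\begin{equation}\label{leaders}
\frac{\PP[Q\cap\U\neq\emptyset]}{\Pi}=\frac1{|Q|}\sum_{x\in Q}\frac{\QQ[A_L^+,\ x\text{ is a leader}]}{W_J}+O(L^{-0.4})+o(1).
\end{equation}
By Lemma \ref{ballot}(ii) we may restrict to $\beta_L/L\le W_L\le2L^{-0.45}$. Call the corresponding numbers $m$ of pioneers admissible; they are at most $CL^2e^{2L}$.

Let $p_L(m)$ be the probability that $0$ is a leader for $m$ independent BRWs started at $(\lfloor e^L\rfloor,0,0,0)$ and conditioned to avoid $0$. Adding a BRW can only help, so $p_L$ is nondecreasing. By Lemma \ref{forget}, moving one pioneer to this standard position relative to $x$ changes the law of its trace in $B(x,r_L)$ by at most $e^{-2L}\nn(L)$. Conditioning it to avoid $x$, an event of probability at least $1/2$, only affects the constant. Thus
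\[
\QQ[x\text{ is a leader}\mid\F_L]=p_L(m)\pm\nn(L)
\]
whenever the number $m$ of pioneers is admissible. A level-$L$ cube contains at most one leader. Comparing the expected number of its leaders with (a), we get $p_L(m)\le CW_L$. So we can write $\sqrt L\,p_L(m)=q_L(\sqrt LW_L)$ for admissible $m$, where $q_L$ is nondecreasing on $(0,\infty)$ and $0\le q_L(y)\le Cy$. The terms of the sum in \eqref{leaders} are then
\[
\int q_L\,d\nu_{L,J}\pm\nn(L),\qquad\text{where}\quad \nu_{L,J}=\frac{\QQ[\sqrt LW_L\in\cdot\,,\,A_L^+]}{\sqrt LW_J}.
\]
By Lemma \ref{ballot}(iii) and (iv), $y\,\nu_{L,J}(dy)$ converges weakly to the probability measure $y\,\nu(dy)$ as $J\to\infty$ and then $L\to\infty$, uniformly in $x$ and in the initial configuration. By Helly's theorem, along a subsequence of values of $L$, $q_L$ converges to a monotone function $q$ at its continuity points. Since the $q_L$ are monotone, $q_L(y)/y$ is bounded and $\nu$ has no atoms, the integrals converge to $c_*=\int q\,d\nu<\infty$. The left side of \eqref{leaders} does not involve $L$, so it converges to $c_*$.

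\emph{Step 5: positivity.} Fix a large $L$ and let $\mathcal Z$ be the number of typical points. We have $\QQ[A_L^+]\ge\EQ[W_L;A_L^+]\ge W_J/2$, so $\E\mathcal Z\ge c\Pi$ by \eqref{typ}. By \eqref{pairs}, $\E\mathcal Z^2\le Cr_L^4\E\mathcal Z$. Hence $\PP[\mathcal Z>0]\ge cr_L^{-4}\Pi$, and $c_*>0$. \qed

\section{Gaussian approximation of the occupation field}\label{gauss}
\subsection{Notation and statement}
We return to the torus. For the rest of the paper $z$ is fixed and
\[
s=\log N,\qquad J=\lfloor s-(\log s)^{30}\rfloor,\qquad K=s-J,\qquad\rho=e^{J-1},\qquad\eps=\rho/N .
\]
Let $v_1,v_2,\dots$ be the vertices off the spine, in order, with positions $X_i$ and offspring numbers $\xi_i$. Let $n$ be an integer with $|n-t_N(z)|\le2N^4$. For $x$ in the continuous torus $N\T$ put
\[
\bar\ell=\frac n{N^4},\qquad\ell_r(x)=\sum_{i\le n}\theta_r(X_i-x),\qquad\hat Z=\frac{\pi^2\kappa}2\ell_\rho,\qquad\hat T=g(J)\hat Z .
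\]

\begin{Prop}\label{coupling}
The snake can be coupled with $\Psi$ so that, outside an event of probability $\exp(-s^{0.01})$ and uniformly in $x\in\T$,
\begin{align}
\hat Z(Nx)&=s\big(4s-5\log s+z-\sqrt8\,\Psi_\eps(x)\big)+O(s^{0.7}),\label{Zhat}\\
\hat T(Nx)&=4s-\log s+z-4c_0+4K-\sqrt8\,\Psi_\eps(x)+o(1).\label{That}
\end{align}
\end{Prop}

\subsection{Auxiliary results}
Reveal the spine and its children at time $0$, and the children of $v_i$ at time $i$. Then $X_i$ is predictable. Let $\mathcal R_n$ be the set of children of the spine among $v_1,\dots,v_n$. Let $\mathcal P_n$ be the set of children of $v_1,\dots,v_n$ that come after $v_n$. For a function $\phi$ and a set $\mathcal B$ of vertices, $\phi(\mathcal B)$ is the sum of $\phi$ over their positions. Counting vertices in two ways gives
\begin{equation}\label{tele}
\sum_{i\le n}\big(\phi(\text{children of }v_i)-\phi(X_i)\big)=\phi(\mathcal P_n)-\phi(\mathcal R_n).
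\end{equation}
Let $\phi_{x,r}$ be the mean-zero solution of $-\frac18\Delta\phi=\theta_r(\cdot-x)-N^{-4}$ on $N\T$. Its $k$-th derivatives at $y$ are $O((r+|y-x|)^{-2-k})$. Put $\mathcal V_r(x)=\sum_{i\le n}(r+|X_i-x|)^{-4}$. For $\phi=\phi_{x,r}$, \eqref{tele} gives
\begin{equation}\label{decomp}
\ell_r(x)-\bar\ell=M_n(\phi)+\phi(\mathcal R_n)-\phi(\mathcal P_n)+O(r^{-2}\mathcal V_r(x)),
\end{equation}
where $M_n(\phi)=\sum_{i\le n}(\phi(\text{children of }v_i)-P\phi(X_i))$ is a martingale. If the increments of a martingale $M$ are bounded by $(1+\xi_i)a_i$, with $a_i$ predictable, the usual exponential supermartingale gives
\begin{equation}\label{freedman}
\PP\Big[|M_n|>C\vt\sum_{i\le n}a_i^2+\lambda^2/\vt\Big]\le2e^{-\lambda^2}\qquad\text{provided }0\le\vt a_i\le c\text{ for all }i .
\end{equation}

\begin{Lem}\label{boundary}
Let $1\le\lambda\le s$ and $\mathcal B\in\{\mathcal R_n,\mathcal P_n\}$. Each of the following fails with probability at most $Ce^{-c\lambda^2}$.
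\begin{enumerate}
\item[(i)] At most $C\lambda sN^2$ spine vertices precede $v_n$, and $\sup_x\sum_{y\in\mathcal B}(1+|y-x|)^{-2}\le C\lambda s$.
\item[(ii)] For $\lambda=s^{0.01}$ and a given $x$, $|\phi_{x,\rho}(\mathcal B)|\le s^{0.6}$.
\end{enumerate}
\end{Lem}
\begin{proof}
Both sets have the following structure. There are a SRW $(S_k)$, an independent i.i.d.\ sequence $(\eta_k)$ with positive mean and an exponential moment, and a random length $\mathsf L$. The set $\mathcal B$ consists of $\eta_k$ neighbours of $S_k$ for each $k<\mathsf L$, and at most $1+\eta_{\mathsf L}$ further neighbours of $S_0$ or $S_{\mathsf L}$. For $\mathcal R_n$, take the spine. For $\mathcal P_n$, follow the ancestors of $v_{n+1}$ backwards. The numbers of younger siblings along this line are the weak ascending ladder height increments of the walk with steps $\xi_n-1,\xi_{n-1}-1,\dots$, which have law $\mu([i+1,\infty))$, $i\ge0$ \cite[Section 1]{LG}.

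We have $|\mathcal B|\le1+2\max_{k\le n}|\sum_{i\le k}(\xi_i-1)|$. So, outside probability $Ce^{-c\lambda^2}$, $|\mathcal B|\le\lambda sN^2$ and $\mathsf L\le H:=C\lambda sN^2$.

Let $h(y)=(A^2+|y-x|^2)^{-1/2}$ for $|y-x|\le N/4$, with $A$ a large constant, and extend it smoothly at scale $N$ with values of order $1/N$. Then $Ph\le h\,(1-c(1+|y-x|)^{-2}+CN^{-2})$. Since $\max h/\min h\le CN$, the corresponding supermartingale gives
\[
\E\exp\Big(c\sum_{k\le H}\frac{1+\eta_k}{(1+|S_k-x|)^2}\Big)\le CNe^{CH/N^2}.
\]
A union bound over lattice points $x$ shows that the sum in the exponent is at most $C\lambda s$ for all $x$, outside probability $e^{-\lambda s}$. This proves (i).

For (ii), write $\phi=\phi_{x,\rho}$. Since $|\phi|\le C\rho^{-2}$ and $H\rho^{-4}=N^{-2+o(1)}$, we can drop the further points and replace $\eta_k$ by its mean, at a cost $O(1)$ and outside the stated probability. Let $\Phi$ be the mean-zero solution of $-\frac18\Delta\Phi=\phi$. Then $|\Phi|\le CK$, $|\nabla\Phi(y)|\le C(\rho+|y-x|)^{-1}$ and $(I-P)\Phi=\phi+O(\rho^{-4})$. So the partial sums of $\phi(S_k)$ up to time $H$ equal $O(K)$ plus a martingale with increments bounded by $C(\rho+|S_k-x|)^{-1}$. The squares of these bounds add up to at most $C\lambda s$, as just shown. Azuma's maximal inequality bounds the martingale by $C\lambda\sqrt{\lambda s}$.
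\end{proof}

\begin{Lem}\label{lln}
Let $\sqrt N\le r\le N/8$, $k=\log(N/r)$ and $1\le\lambda\le s$. For each $x$, outside probability $Cse^{-c\lambda^2}$, we have $\mathcal V_r(x)\le Ck(s^2+\lambda^2k)$. If $\lambda^2k\le s^2$, we also have $|\ell_r(x)-\bar\ell|\le C\lambda s\sqrt k$.
\end{Lem}
\begin{proof}
Since $\theta(0)>0$, $\mathcal V_r\le Ck(\bar\ell+\max_{r'}\ell_{r'})$, where $r'$ runs over the radii $2^ir\le N/4$. At each $r'$ apply \eqref{decomp}, Lemma \ref{boundary}(i), and \eqref{freedman} with $\vt=\delta/k$. This gives
\[
\mathcal V_r\le C(\delta+k/N)\mathcal V_r+Ck(s^2+\lambda^2k/\delta).
\]
A small constant $\delta$ yields the first claim. For the second, repeat at the radius $r$ with $\vt=\lambda/(s\sqrt k)$.
\end{proof}

\subsection{Proof of Proposition \ref{coupling}}
Take $\lambda=s^{0.01}$ and $r=\rho s^{-6}$, and fix a net of mesh $rs^{-3}$ in $N\T$. It has at most $e^{CK}$ points, so bounds that fail with probability $Cse^{-c\lambda^2}$ may be assumed to hold at all of them. By the Borell--TIS inequality we may also assume $|\Psi_\eps|\le\lambda\sqrt K$ and $|\nabla\Psi_\eps|\le\lambda/\eps$ everywhere. Since $|\nabla\ell_r|\le C\mathcal V_r/r$, and likewise for $\rho$, it is enough to prove \eqref{Zhat} on the net. For the same reason, Lemma \ref{lln} gives $\ell_r=\bar\ell(1+O(s^{-0.9}))$ everywhere.

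Partition $N\T$ into equal cubic cells $\mathsf c$ with side of order $\rho s^{-3}$. Integrate $\ell_r$ over a cell shrunk or enlarged by $r$. This shows that each cell is visited $\bar\ell|\mathsf c|(1+O(s^{-0.9}))$ times. Put $n'=\lfloor(1-s^{-0.8})\bar\ell|\mathsf c|\rfloor$, and let $\Xi_{\mathsf c}$ be the sum of $\xi_i-1$ over the first $n'$ visits to $\mathsf c$. As $X_i$ is predictable, we can build the snake by drawing $\xi_i$ from an i.i.d.\ stack attached to the cell of $X_i$. Hence the $\Xi_{\mathsf c}$ are independent sums of $n'$ i.i.d.\ variables.

Fix a point $Nx$ of the net. Let $\phi=\phi_{Nx,\rho}$, and let $\bar\phi$ be its average over cells. Then $M_n(\phi)-\sum_{\mathsf c}\bar\phi(\mathsf c)\Xi_{\mathsf c}$ is the sum of two martingales. The first comes from replacing $\phi$ by $\bar\phi(X_i)$ in the $i$-th increment, and has $a_i=Cs^{-3}(\rho+|X_i-Nx|)^{-2}$. The second comes from the visits after the $n'$-th, and has
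\[
\sum_{i\le n}a_i^2\le Cs^{-0.8}\,\bar\ell\int\bar\phi^2\le Cs^{1.2}K .
\]
By \eqref{freedman} with $\vt=s^{-0.6}$, both are $O(s^{0.7})$. With \eqref{decomp} and Lemma \ref{boundary}(ii) we obtain
\[
\ell_\rho(Nx)-\bar\ell=\sum_{\mathsf c}\bar\phi(\mathsf c)\Xi_{\mathsf c}+O(s^{0.7}).
\]

By the Koml\'os--Major--Tusn\'ady theorem \cite{KMT} there are independent standard normals $\mathcal N_{\mathsf c}$ with $|\Xi_{\mathsf c}-\sigma\sqrt{n'}\mathcal N_{\mathsf c}|\le s^2$, outside probability $e^{-cs^2}$. The resulting error is at most $e^{CK}\rho^{-2}$. Choose the white noise so that $\mathcal W(\mathsf c/N)=N^{-2}|\mathsf c|^{1/2}\mathcal N_{\mathsf c}$. Since $N^2\phi(Ny)=8\,\mathsf G*\theta_\eps(y-x)$, the sum $\sum_{\mathsf c}\bar\phi(\mathsf c)|\mathsf c|^{1/2}\mathcal N_{\mathsf c}$ equals $-\frac{\sqrt8}\pi\Psi_\eps(x)$ up to a Gaussian error of variance $O(s^{-6}K)$. Moreover $\sigma\sqrt{n'/|\mathsf c|}=\frac{4\sigma^2}\pi s\,(1+O(s^{-0.8}))$. Multiplying by $\pi^2\kappa/2=\pi^2/(4\sigma^2)$ gives \eqref{Zhat}. Finally, \eqref{gasym} gives $sg(J)=1+(K+\log s-c_0+o(1))/s$, and \eqref{That} follows. \qed

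\section{From one cube to the torus}\label{torus}
\paragraph{Overview of the proof.} We condition on a skeleton of the tree, a form of the classical backbone decomposition. Uncovered points stay away from it, and the cubes away from it are nearly independent. Their probabilities of being uncovered are given by Proposition \ref{cube}, and Proposition \ref{coupling} identifies the sum of these probabilities with the chaos.

\subsection{The skeleton}
Write $\gamma=\gamma_J$, $\beta=\beta_J$, $R=e^{J+\gamma}$ and $p=R^{-4}$. Mark each $v_i$ independently with probability $p$. Let $v_\tau$ be the $\lfloor p\,t_N(z)\rfloor$-th marked vertex. Call an event \emph{exceptional} if it has probability $O(N^{-100})$. Outside such an event $|\tau-t_N(z)|\le2N^4$, by Bernstein's inequality. As $\tau$ is independent of the snake, Section \ref{gauss} applies with $n=\tau$. From now on $\hat T$ refers to this choice, and $\U=\T_N\setminus\{X_1,\dots,X_\tau\}$.

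The \emph{skeleton} consists of the marked vertices up to $v_\tau$ and all their ancestors. Let $\Sk$ be generated by the skeleton, its marks, the children of its vertices and all their positions. The other vertices before $v_\tau$ form complete subtrees, which we call \emph{twigs}. Given $\Sk$, they are independent BRWs, projected to the torus and conditioned to carry no mark.

The probability $\varrho$ that a tree has no mark solves $\varrho=(1-p)f(\varrho)$, so $1-\varrho\asymp R^{-2}$. A twig is a Galton--Watson tree with mean offspring $(1-p)f'(\varrho)\le1-cR^{-2}$. By a first moment bound, the event that some twig reaches distance $Rs^2$ from its root is exceptional. After deleting such twigs,
\begin{equation}\label{range}
\text{regions more than $2Rs^2$ apart are independent given }\Sk .
\end{equation}
The deletion changes all expectations below by $O(N^{-50})$, and we use it without further mention.

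Tile $\{0,\dots,N-1\}^4$ by level-$J$ cubes, which we identify with solid cubes when integrating. A cube is \emph{regular} if it lies in $NO\cap[0,N)^4$ and the skeleton stays at distance more than $2e^J$ from its centre. The other points of $NO$ are \emph{irregular}.

\begin{Lem}\label{first}
For every $\delta>0$ there are events $\G\in\Sk$, with probability at least $1-\delta$ for large $N$, such that for $Y_x=\one\{x\in\U\}$ or $Y_x=e^{-\hat T(x)}$, uniformly in $x$,
\[
\E[Y_x;\G]\le s^CN^{-4},\qquad\E[Y_x;\G,\text{ the skeleton meets }B(x,3e^J)]\le\nn(s)N^{-4}.
\]
Here the constants may depend on $\delta$.
\end{Lem}
\begin{proof}
\emph{The event.} Let $\chi$ be a smooth radial probability density supported in $\{\frac1{20}<|y|<\frac1{10}\}$, and $\chi_N=N^{-4}\chi(\cdot/N)$. Let $\G$ be the event that, for all $x$,
\[
\sum_{y\in\mathcal P_\tau}(1+|y-x|)^{-2}\le As,\qquad\frac{\pi^2\kappa}{2p}\sum_{i\le\tau,\ v_i\text{ marked}}\chi_N(X_i-x)\ge4s^2-6s\log s .
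\]
By Bernstein's inequality, outside an exceptional event the last left side is $\frac{\pi^2\kappa}2\sum_{i\le\tau}\chi_N(X_i-x)+O(1)$. So the second condition holds with probability tending to one, by \eqref{Zhat} convolved with $\chi$. The first has probability at least $1-\delta/2$ if $A$ is large, by Lemma \ref{boundary}(i).

\emph{A subsolution.} If $Y_x=\one\{x\in\U\}$, take $V=v\one_{\{x\}}$ with $v=v(A)>0$ small. Otherwise take $V=g(J)\frac{\pi^2\kappa}2\theta_\rho(\cdot-x)$. In both cases $Y_x\le\exp(-\sum_{i\le\tau}V(X_i))$. Put $h_V=-\log(1-u_V)$ and $\Hh h=-\log f(Pe^{-h})$, so that \eqref{uV} reads $h_V=V+\Hh h_V$. Write $d=|y-x|$. By Proposition \ref{hit} or Lemma \ref{smooth}, there is $e_s=C(\log s)/s$ with $|sd^2h_V/\kappa-1|\le e_s$ for $N/20\le d\le N/2$. Define
\[
\phi=\frac\kappa s\Big[(1-2e_s)\,(|\cdot|^{-2}*\chi_N)(\cdot-x)+50e_sN^{-2}\Big],\qquad h=(h_V-\phi)_+ .
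\]
By Newton's theorem the convolution is at most $d^{-2}$, equals $d^{-2}$ for $d\ge N/10$, and is constant for $d\le N/20$. Hence $h>0$ on the support of $\chi_N(\cdot-x)$, and $h=0$ for $N/4\le d\le N/2$. We extend $h$ by zero to the torus.

Jensen's inequality and $f(ae^{-t})\ge f(a)e^{-t}$ (for $a\le1$, $t\ge0$) give $\Hh(h+\phi)\le\Hh h+\tilde P\phi$, where $\tilde P$ is the step law tilted by $e^{-h}$. Also $\tilde P\phi=P\phi+O(N^{-5})$, since $h=O(N^{-2})$ wherever $\phi$ is not locally constant. Where $h>0$ we use $\Hh(h+\phi)\ge\Hh h_V=h+\phi-V$, and elsewhere we use $\Hh h\ge0$. We obtain
\begin{equation}\label{sub}
\Hh h-h\ge-V+(1-2e_s)\frac{\pi^2\kappa}{2s}\chi_N(\cdot-x)-CN^{-5}.
\end{equation}

\emph{Change of measure.} Define $\PP^h$ by weighting the offspring of each $v_i$ by $\exp(\Hh h(X_i)-h(\text{children of }v_i))$, leaving the spine and the marks unchanged. By \eqref{tele} and \eqref{sub}, on $\G$ and outside an exceptional event, its density at time $\tau$ is at least $s^{-C}N^4\,Y_x\,e^{-h(\mathcal P_\tau)}$.

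The vertices of $\mathcal P_\tau$ are children of the skeleton. If $V$ is smooth, or if the skeleton avoids $B(x,\sqrt N)$, then $h\le Cs^{-1}(1+d)^{-2}$ on them and $h(\mathcal P_\tau)\le CA$. In the remaining case, $u_V\le G*V$ gives $h\le Cv(1+d)^{-2}$, so $h(\mathcal P_\tau)\le CvAs\le s/10$. The lemma therefore follows once we show, for $r\in\{\sqrt N,3e^J\}$ and some event $E$ whose complement is exceptional under $\PP$, that
\begin{equation}\label{near}
\PP^h[E,\text{ the skeleton meets }B(x,r)]\le s^Cr^2/R^2 .
\end{equation}

Let $E$ be the event that:
\begin{itemize}
\item at most $Cs^2N^2$ spine vertices precede $v_\tau$;
\item at most $Cs^4r^4$ of $X_1,\dots,X_\tau$ lie in $B(x,2r)$;
\item every vertex up to $v_\tau$ is within distance $r$ of its $r^2/s^2$ nearest ancestors.
\end{itemize}
Its complement is exceptional, by Lemmas \ref{boundary} and \ref{lln} with $\lambda=s$ and Gaussian bounds for the SRW. Under $\PP^h$ offspring numbers are stochastically smaller than $\mu$. So, given the past, the subtree of $v_i$ carries a mark with probability at most $CR^{-2}$. Each spine vertex is uniformly distributed. Hence the expected number of skeleton vertices in $B(x,2r)$, on $E$, is at most $Cs^4r^4/R^2$. If $E$ holds and the skeleton meets $B(x,r)$, then this number is at least $r^2/s^2$, or $u_0$ lies in $B(x,2r)$. Markov's inequality gives \eqref{near}.
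\end{proof}

The cubes cut by the boundary of $NO\cap[0,N)^4$ occupy a fraction $O(e^{-K})$ of the torus. Hence
\begin{equation}\label{irr}
\E\Big[\#\{\text{irregular points of }\U\}+\int_{\text{irregular}}e^{-\hat T(x)}dx;\ \G\Big]\le\nn(s).
\end{equation}
As $\delta$ is arbitrary, we may argue on $\G$ when proving convergence in probability.

\subsection{Auxiliary results}
For a regular cube $Q$, let $\F_Q$ be generated by $\Sk$ and the twigs pruned at its ball $B_J$. Define $T_j$, $W_j$ and $D_j$ from the twigs as in Section \ref{local}. Write
\[
T_Q=T_J,\qquad a_Q=T_Q-4J,\qquad\hat a=\hat T-4J,\qquad j_*=\lfloor J-4\gamma\rfloor .
\]
By \eqref{TW}, $JW_J=a_Q+O(\log s)$ when $|a_Q|\le5K$.

\begin{Lem}\label{transfer}
Let $Q$ be regular and $x\in Q$.
\begin{enumerate}
\item[(i)] If $a_Q\le5K$, then $\PP[x\in\U\mid\F_Q]\asymp e^{-T_Q}$. Otherwise $\E[Y_x\mid\F_Q]\le Ce^{-4J-5K}$ for both choices of $Y_x$.
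\item[(ii)] If $-\beta/2\le a_Q\le5K$, then $\PP[Q\cap\U\ne\emptyset\mid\F_Q]\le C|Q|e^{-T_Q}(|a_Q|+\beta)/s$.
\item[(iii)] If $2\beta^2\le a_Q\le K$, this probability is $(c_*+o(1))|Q|e^{-T_Q}a_Q/s$. Moreover $\PP[x\in\U,\,D_{j_*}(x)^c\mid\F_Q]\le\nn(s)e^{-T_Q}$.
\item[(iv)] If $|a_Q|\le5K$ and $\lambda\in\{1,2\}$, then $\E[e^{-\lambda\hat T(x)}\mid\F_Q]=\exp(-\lambda T_Q+4b(e)\lambda^2+o(1))$.
\item[(v)] Put $\pi_*=Ce^{-4j_*-\beta_{j_*}/2}$. Then $\PP[D_{j_*}(x)\mid\Sk]\le\pi_*$. If $|x-y|\ge e^{J-2\gamma}$, then $\PP[y\in\U,D_{j_*}(x)\mid\Sk]\le\pi_*\PP[y\in\U\mid\Sk]$.
\end{enumerate}
\end{Lem}
\begin{proof}
Suppose first that the pioneers start unconditioned BRWs in $\Z^4$. Then the claims follow from \eqref{unc}, Proposition \ref{cube}, \eqref{short}, Lemma \ref{smooth} with $\vt=\lambda g(J)$, and the proof of Lemma \ref{pair}. For the second part of (i), discard the excess pioneers.

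It remains to compare with twigs. Each claim involves at most $Cs^2e^{2J}$ pioneers. A BRW carries a mark or reaches distance $R$ with probability at most $CR^{-2}$, and $s^2e^{2J}R^{-2}=\nn(s)$. So conditioning on the absence of marks has density at most $1+\nn(s)$. Let $Y$ be $\one\{x\in\U\}$ or $e^{-\lambda\hat T(x)}$. It can only decrease under projection to the torus. It is a product over the pioneers of independent factors in $[0,1]$, each with mean at least $1/2$. Hence the configurations in which some BRW is marked or reaches distance $R$ contribute at most $\nn(s)\E Y$ to $\E Y$. The two laws weighted by $Y$ thus differ by at most $\nn(s)\E Y$ in total variation, which suffices for every claim.
\end{proof}

Define
\[
F(a)=a\one\{2\beta^2\le a\le K\},\qquad\bar F(a)=\beta^2\one\{|a|\le3\beta^2\}+K\one\{K/2\le a\le6K\},
\]
and for a function $\Phi$ put $\hat\Lambda(\Phi)=s^{-1}\int_{NO}e^{-\hat T(x)}\Phi(\hat a(x))\,dx$.

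\begin{Lem}\label{chaos}
$\E\hat\Lambda(\bar F)\to0$, and $\hat\Lambda(F)$ converges in law to $c_1e^{-z}\D(O)$, where $c_1>0$ does not depend on $z$ or $O$.
\end{Lem}
\begin{proof}
Put $\alpha=8\E[\Psi_\eps^2]-\sqrt8\,\Psi_\eps$, and note that $\E[\Psi_\eps^2]-K$ converges. When \eqref{That} holds,
\[
s^{-1}e^{-\hat T(Nx)}N^4dx=(c+o(1))e^{-z}\M_\eps(dx),\qquad\hat a(Nx)=\alpha(x)+O(\log s),
\]
with $c$ depending only on $\mu$ and $\theta$. Under the law weighted by the density of $\M_\eps$ at $x$, $\alpha(x)$ is centred Gaussian with variance $8K+O(1)$. Since $\hat\Lambda(\bar F)\le e^{5K}$ always,
\[
\E\hat\Lambda(\bar F)\le C\beta^4/\sqrt K+CKe^{-cK}+e^{5K}\exp(-s^{0.01})\to0 .
\]
Next, $\PP[\alpha(x)\le-\beta^2]\le Ce^{-4K-\beta^2}$. A union bound over a grid of mesh $\eps/s$, with the gradient bound on $\Psi_\eps$ used in Section \ref{gauss}, shows that $\min\alpha\ge-2\beta^2$ with probability tending to one. In that case $|F(\hat a)-\alpha|\le C\beta^2+\alpha\one\{\alpha\ge K/2\}$. The integral of this bound against $\M_\eps$ tends to zero in probability: for the first term by the tightness in Theorem \ref{gmc}, and for the second by its expectation. So the positive measures $F(\hat a)\M_\eps$ converge weakly to $\sqrt8\,\D$. Finally $\D(\partial O)=0$ almost surely, by translation invariance and Fubini's theorem.
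\end{proof}

By Lemma \ref{transfer}(i), $\PP[Q\text{ regular},\,a_Q<-\beta/2,\,\G]\le Ce^{4J-\beta/2}\PP[x\in\U,\G]$ for $x\in Q$. There are at most $CN^4e^{-4J+4\gamma}$ cubes, so Lemma \ref{first} gives
\begin{equation}\label{low}
\E\big[\#\{Q\text{ regular}:a_Q<-\beta/2\};\G\big]\le\nn(s).
\end{equation}

\begin{Lem}\label{intensity}
The variable $\Lambda=s^{-1}\sum_{Q\text{ regular}}|Q|\,\E[e^{-T_Q}F(a_Q)\mid\Sk]$ converges in law to $c_1e^{-4b(e)}e^{-z}\D(O)$.
\end{Lem}
\begin{proof}
Let $|a_Q|\le5K$ and $x\in Q$. By Lemma \ref{transfer}(iv), $\E[e^{-\hat T}e^{|\hat T-T_Q|}\mid\F_Q]\le Ce^{-T_Q}$. Hence
\begin{equation}\label{close}
\E\big[e^{-\hat T};|\hat a-a_Q|>\beta\mid\F_Q\big]\le\nn(s)\,\E[e^{-\hat T}\mid\F_Q].
\end{equation}
If $|\hat a-a_Q|\le\beta$, then $|F(\hat a)-F(a_Q)|\le F(\hat a)/\beta+3\bar F(\hat a)$. Therefore
\[
e^{4b(e)}e^{-T_Q}F(a_Q)=\E\Big[e^{-\hat T}\big((1+o(1))F(\hat a)+O(\bar F(\hat a))\pm\nn(s)\big)\ \Big|\ \F_Q\Big].
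\]
Let $\hat\Lambda'$ be the contribution of the regular cubes to $\hat\Lambda(F)$. Cubes with $|a_Q|>5K$ contribute nothing to $\Lambda$, and $o(1)$ to $\E[\hat\Lambda';\G]$. For $a_Q>5K$ this follows from Lemma \ref{transfer}(i). For $a_Q<-5K$ it follows from \eqref{low} and the bound $e^{-\hat T}F(\hat a)\le Ke^{-4J-2\beta^2}$. Summing over cubes and using Lemmas \ref{first} and \ref{chaos}, we find that $e^{4b(e)}\Lambda$ equals $(1+o(1))\E[\hat\Lambda'\mid\Sk]$ plus a term tending to zero in probability.

By \eqref{range} and the same pointwise bound,
\[
\mathrm{Var}(\hat\Lambda'\mid\Sk)\le C(Rs^2)^4Ke^{-4J-2\beta^2}\,\E[\hat\Lambda'\mid\Sk]=\nn(s)\,\E[\hat\Lambda'\mid\Sk].
\]
Its expectation on $\G$ tends to zero, by Lemma \ref{first}. Finally $\hat\Lambda(F)-\hat\Lambda'\to0$ in probability by \eqref{irr}, and Lemma \ref{chaos} concludes.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
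For a regular cube $Q$, let $I_Q$ be the event that $2\beta^2\le a_Q\le K$ and that $D_{j_*}(x)$ holds for some $x\in Q$ at distance at least $e^{J-2\gamma}$ from $Q^c$.

We first show that, with probability tending to one, $\U\cap NO\ne\emptyset$ if and only if some $I_Q$ occurs. The other ways to be uncovered are excluded as follows.
\begin{itemize}
\item Irregular points are excluded by \eqref{irr}, and cubes with $a_Q<-\beta/2$ by \eqref{low}.
\item Cubes with $a_Q>5K$ contain on average at most $CN^4e^{-4J-5K}=Ce^{-K}$ uncovered points.
\item Suppose $a_Q\in[-\beta/2,2\beta^2)\cup(K,5K]$. By Lemma \ref{transfer}(ii), (iv) and \eqref{close},
\[
\PP[Q\cap\U\neq\emptyset\mid\F_Q]\le Cs^{-1}\int_Q\E[e^{-\hat T}\bar F(\hat a)\mid\F_Q]\,dx .
\]
These cubes contribute at most $C\E\hat\Lambda(\bar F)\to0$.
\item Suppose $2\beta^2\le a_Q\le K$. The boundary layer is a fraction $O(e^{-\gamma})$ of $Q$. So, by Lemma \ref{transfer}(i) and (iii), $\PP[Q\cap\U\ne\emptyset,\,I_Q^c\mid\F_Q]\le\nn(s)|Q|e^{-T_Q}$. On $\G$ the sum over $Q$ has expectation $\nn(s)$, by Lemma \ref{first}.
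\end{itemize}
The last estimate and Lemma \ref{transfer}(iii) also give $\sum_Q\PP[I_Q\mid\Sk]=(c_*+o(1))\Lambda$.

Write $Q\sim Q'$ if the cubes are within distance $3Rs^2$. By \eqref{range}, given $\Sk$, the event $I_Q$ is independent of the family $\{I_{Q'}:Q'\not\sim Q\}$. The Chen--Stein bound \cite[Theorem 1]{AGG} then states that
\[
\Big|\PP[\text{no }I_Q\text{ occurs}\mid\Sk]-e^{-\sum_Q\PP[I_Q\mid\Sk]}\Big|\le\sum_{Q\sim Q'}\PP[I_Q\mid\Sk]\,\PP[I_{Q'}\mid\Sk]+\sum_{Q\sim Q',\,Q\ne Q'}\PP[I_Q\cap I_{Q'}\mid\Sk].
\]
By Lemma \ref{transfer}(v) the right side is at most
\[
C(Rs^2)^4\pi_*\,\E\big[|\U|\,\big|\,\Sk\big]\le Cs^8e^{20\gamma-\beta_{j_*}/2}\,\E\big[|\U|\,\big|\,\Sk\big].
\]
Its expectation on $\G$ is $\nn(s)$, by Lemma \ref{first}. With Lemma \ref{intensity} we conclude that
\[
\PP[\U\cap NO=\emptyset]\to\E\big[\exp(-c_\mu e^{-z}\D(O))\big],\qquad c_\mu=c_*c_1e^{-4b(e)}\in(0,\infty).
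\]

It remains to remove the random time. The spine vertices before $v_\tau$ belong to the skeleton, so they visit no regular cube. By \eqref{irr}, counting their visits does not change the limit. By Lemma \ref{boundary}(i), the rank of $v_\tau$ in the full order is $t_N(z)+O(N^4)$ with probability tending to one. For every $\delta>0$ and large $N$, this lies between $t_N(z-\delta)$ and $t_N(z+\delta)$. Since $\U_N(t)$ decreases in $t$ and the limit is continuous in $z$, the first statement of the theorem follows. The second is the case $O=\T$. \qed

\end{document}
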